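\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Maintheorem}{Theorem}
\renewcommand{\theMaintheorem}{\Alph{Maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\NRP}{\mathbf{NRP}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\eps}{\epsilon}
\newcommand{\interior}{\operatorname{int}}
\renewcommand{\emptyset}{\varnothing}

\title{Regionally proximal relations and characteristic factors\\
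for arbitrary group and semigroup actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a minimal homeomorphism, the higher-order regionally proximal relations
determine the factors that govern multiple recurrence. We develop this theory
for general actions, with no assumption of commutativity, amenability, or
metrizability. For minimal actions of an arbitrary group $G$, we show that
dynamical cubes are characteristic for recurrence along every subgroup of
$G^{k+1}$ that contains the diagonal. For commuting transformations, we show
that they are characteristic for all polynomial configurations, and we
construct topological analogues of Austin's pleasant extensions. The
characteristic factor theorems of Glasner, Huang, Shao, Weiss, and Ye and of
Qiu are special cases. We also define the regionally proximal relation of order
$d$ for arbitrary semigroups and prove that it is an equivalence relation in
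every minimal system, answering a question of Blahodatna, Detmold, Glasscock,
and Le.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, an \emph{$S$-system} is a compact Hausdorff space $X$ on which a
discrete semigroup $S$ acts by continuous maps. It is \emph{minimal} if every
orbit is dense. If $S$ has no element that is an identity and acts as one, we
adjoin such an element; this affects neither minimality nor factors. The letter
$G$ always denotes a group. Constant tuples are written in bold, as in
$\mathbf x=(x,\dots,x)$.

Let $J$ be a finite set and $P\subseteq S^J$. Multiple recurrence along $P$ is
encoded by the space
\[
 \Omega_P(X)=\overline{\{(h_jx)_{j\in J}\mid h\in P,\ x\in X\}}\subseteq X^J .
\]
A \emph{pattern} is a submonoid $H\subseteq S^J$ that contains all constant
tuples. When $S$ is a group, we require $H$ to be a subgroup. Arithmetic
progressions in an abelian group form a pattern, and so do the homothetic
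copies of a finite subset of $\Z^r$.

\subsection{Regional proximality and characteristic factors}

A basic problem is to find a simple factor of $X$ that determines
$\Omega_P(X)$. In topological dynamics this can be expected only up to nowhere
dense sets, so we phrase it in terms of open sets. Write $A\approx B$ if $A$
and $B$ have the same closure.

\begin{definition}\label{def:char}
Let $X$ be a minimal $G$-system, $P\subseteq G^J$, and $i\in J$. A \emph{dual
set of $P$ at $i$} is a set of the form
\begin{equation}\label{eq:dual}
 D=\bigcup_{h\in P}\ \bigcap_{j\ne i}h_ih_j^{-1}U_j,
 \qquad U_j\subseteq X\text{ open}.
\end{equation}
A family $\cD$ of open sets is \emph{characteristic for $P$ at $i$} if every
such $D$ has the same closure as some union of members of $\cD$. A factor
$\pi:X\to Y$ is \emph{characteristic for $P$ at $i$} if the family
$\{\pi^{-1}O\mid O\subseteq Y\text{ open}\}$ is. We omit ``at $i$'' if the
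property holds for every $i\in J$.
\end{definition}

If $\pi$ is characteristic, then $\Omega_P(X)$ meets an open box $\prod_jU_j$
exactly when $\Omega_P(Y)$ meets $\prod_j\interior\pi U_j$. If $\pi$ is also
open, then $\Omega_P(X)$ is the full preimage of $\Omega_P(Y)$, and in the
metrizable case one obtains a topological characteristic factor in the sense of
Glasner \cite{Gl94}. See Lemma~\ref{lem:char}.

The following results are the background for this paper.
\begin{enumerate}
\item For minimal $\Z$-systems, the regionally proximal relation $\RP^{[d]}$ of
order $d$ is an equivalence relation, and the quotient is the largest factor
that is an inverse limit of $d$-step nilsystems (Host, Kra, and Maass
\cite{HKM}; Shao and Ye \cite{SY}). Glasner, Gutman, and Ye \cite{GGY} found a
version $\NRP^{[d]}$ that is an equivalence relation for minimal actions of all
groups.
\item\label{fact:ghswy} For minimal metrizable $\Z$-systems, $X/\RP^{[k-1]}$ is
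characteristic for progressions of length $k+1$ (Glasner, Huang, Shao, Weiss,
and Ye \cite{GHSWY}). Cubes were treated by Cai and Shao \cite{CS}.
\item\label{fact:qiu} For the same systems, $X/\bigcap_d\RP^{[d]}$ is
characteristic for polynomial progressions (Qiu \cite{Qiu}), and a finite order
suffices (Ye and Yu \cite{YY}).
\item In ergodic theory, the averages of several commuting transformations are
controlled by directional cubes (Host \cite{Host}). After passing to an
extension, they are controlled by joins of invariant factors (Austin
\cite{Austin}).
\end{enumerate}
Further topological work concerns weakly mixing actions of nilpotent groups
\cite{HSY}, commuting minimal transformations \cite{SX}, and directional cubes
\cite{DS,CDM}. Recently, \'Alvarez \cite{Alv} studied higher-order regionally
proximal relations and characteristic factors for group actions.

Our starting point is the paper of Blahodatna, Detmold, Glasscock, and Le
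\cite{BDGL}. They treat the relation of order one for commutative semigroups by
means of ultrafilters and a space of corners, without invariant measures, and
they ask for a higher-order theory for arbitrary semigroups. We provide such a
theory. We then show that arguments free of measures also yield the
characteristic factors. Our main results are Theorems~\ref{thm:B} and
\ref{thm:D}.

\subsection{The higher-order relations for arbitrary semigroups}

Let $V=\{0,1\}^k$, with bottom vertex $\zero$ and top vertex $\one$. The
\emph{facets in direction $j$} are $\{\eps\mid\eps_j=0\}$ and
$\{\eps\mid\eps_j=1\}$. For $F\subseteq V$, let $s^F$ be the tuple equal to $s$
on $F$ and to the identity elsewhere. Given submonoids $S_1,\dots,S_k$ of $S$,
the \emph{cube pattern}
\[
 C(S_1,\dots,S_k)\subseteq S^V
\]
is generated by the constant tuples and the tuples $s^F$, where $s\in S_j$ and
$F$ is a facet in direction $j$.

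\begin{definition}
Let $X$ be an $S$-system, $d\ge1$, and $k=d+1$. Put
$Q(X)=\Omega_{C(S,\dots,S)}(X)$. We write $(x,y)\in\NRP^{[d]}$ if
$(x,\dots,x,y)\in Q(X)$, where $y$ sits at the vertex $\one$. Put
$\NRP^{[\infty]}=\bigcap_d\NRP^{[d]}$.
\end{definition}

For groups, this is the definition in \cite{GGY}. The first three parts of the
next theorem answer Questions 7.1 and 7.2 of \cite{BDGL}.

\begin{Maintheorem}\label{thm:A}
Let $S$ be any semigroup, $X$ be a minimal $S$-system, and $d\ge1$.
\begin{enumerate}
\item The relation $\NRP^{[d]}$ is a closed, invariant equivalence relation
that contains all proximal pairs.
\item Every factor map $X\to Y$ sends $\NRP^{[d]}_X$ onto $\NRP^{[d]}_Y$. The
quotient $X/\NRP^{[d]}$ is the largest factor on which $\NRP^{[d]}$ is trivial,
and $S$ acts on it by homeomorphisms. If $S$ is finitely generated, it is an
inverse limit of $d$-step nilsystems.
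\item If $S$ is commutative, then $\NRP^{[d]}$ equals the relation $\RP^{[d]}$
of \cite[Section 7]{BDGL}.
\item Let $H\subseteq S^{d+2}$ be a pattern whose projection to each pair of
coordinates is all of $S^2$. A tuple in $X^{d+2}$ that is uniformly recurrent
under the diagonal action belongs to $\Omega_H(X)$ if and only if its image
belongs to $\Omega_H(X/\NRP^{[d]})$.
\end{enumerate}
\end{Maintheorem}

For general semigroups, the quotient does not govern all open boxes; see
Example~\ref{ex:free}. For groups it does, as we describe next.

\subsection{Cubes are characteristic for every pattern}

For a pattern $H\subseteq G^J$ and distinct $i,j\in J$, put
\[
 G_{ij}=\{h_ih_j^{-1}\mid h\in H\}=\{h_i\mid h\in H,\ h_j=1\}.
\]
This is a normal subgroup of $G$. A \emph{cubic dual set along
$G_1,\dots,G_k$} is a dual set of $C(G_1,\dots,G_k)$. The cube pattern is
invariant under reflections of $V$, so the choice of vertex does not matter.

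\begin{Maintheorem}\label{thm:B}
Let $G$ be any group, $X$ be a minimal $G$-system, and
$H\subseteq G^{\{0,\dots,k\}}$ be any pattern. The cubic dual sets along
$G_{01},\dots,G_{0k}$ are characteristic for $H$ at $0$.
\end{Maintheorem}

For instance, if commuting homeomorphisms $T_1,\dots,T_k$ generate a minimal
action, then $\bigcup_n(T_1^{-n}U_1\cap\dots\cap T_k^{-n}U_k)$ has the same
closure as a union of sets of the form
\[
 \bigcup_{n_1,\dots,n_k\in\Z}\ \bigcap_{\eps\ne\zero}
 T_1^{-\eps_1n_1}\cdots T_k^{-\eps_kn_k}O_\eps,\qquad O_\eps\text{ open}.
\]
This is a topological counterpart of Host's theorem, and it needs no hypothesis
on the individual transformations. When the groups $G_{ij}$ are large, the
cubic dual sets come from the factor in Theorem~\ref{thm:A}. Below,
``transitive'' means topologically transitive.

\begin{Maintheorem}\label{thm:C}
Let $X$ be a minimal $G$-system and $H\subseteq G^{\{0,\dots,k\}}$ be a
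pattern, $k\ge2$. Suppose that either
\begin{enumerate}
\item $G_{ij}=G$ for all $i\ne j$, or
\item $G$ is abelian, and each $G_{ij}$ has finite index or is transitive on
$X$.
\end{enumerate}
Then $X/\NRP^{[k-1]}$ is characteristic for $H$.
\end{Maintheorem}

The second case covers progressions in every abelian group in which $k!\,G$ has
finite index, such as $\Z^r$, $\mathbb Q$, and vector spaces of characteristic
greater than $k$. For $G=\Z$ it is Fact~\ref{fact:ghswy}. The instances of
Theorem~\ref{thm:C} that concern cubes or abelian progressions may overlap with
\cite{Alv,SX}. Corollary~\ref{cor:comm} extends the theorem to commutative
semigroups.

\subsection{Commuting transformations}

Polynomial configurations do not form a group, but they can be reduced to
Theorem~\ref{thm:B}. For a $\Z^r$-system, we write $T^v$ for the action of
$v\in\Z^r$.

\begin{Maintheorem}\label{thm:D}
Let $X$ be a minimal $\Z^r$-system. Let $p_0,\dots,p_k:\Z\to\Z^r$, $k\geq 1$,
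be polynomials with non-constant pairwise differences, and put
$P=\{(p_0(n),\dots,p_k(n))\mid n\in\Z\}$.
\begin{enumerate}
\item The family of all cubic dual sets along finite lists of non-trivial
cyclic subgroups is characteristic for $P$.
\item If $r=1$, or if $T^v$ is transitive for all $v\ne0$, then
$X/\NRP^{[\infty]}$ is characteristic for $P$.
\end{enumerate}
\end{Maintheorem}

The case $r=1$ is Qiu's theorem from Fact~\ref{fact:qiu}. We deduce a result on
dense polynomial orbits in Corollary~\ref{cor:dense}.

Our last theorem makes the characteristic factors for corners explicit, at the
cost of an extension. Let $e_1,\dots,e_k$ be the standard basis of $\Z^k$, and
put $e_0=0$.

\begin{Maintheorem}\label{thm:E}
Every minimal $\Z^k$-system $X$ has a minimal extension $\widetilde X$,
metrizable if $X$ is, with the following property. For each $0\le i\le k$, the
factor of $\widetilde X$ generated by the continuous functions that are
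invariant under one of the maps $T^{e_i-e_j}$, $j\ne i$, is characteristic at
$i$ for the pattern $\{(a+ne_j)_{j=0}^k\mid a\in\Z^k,\ n\in\Z\}$.
\end{Maintheorem}

\subsection{Methods and outline}

The architecture of our proofs comes from ergodic theory: the
Cauchy--Schwarz argument on cubes of Host and Kra \cite{HK}, Bergelson's PET
induction \cite{Berg}, and Austin's iterated extensions \cite{Austin}. What is
new is a topological replacement for their analytic steps. The interior of an
image serves as a conditional expectation. The fact that such interiors are
non-empty, applied to spaces of configurations, replaces both the
Cauchy--Schwarz inequality (Theorem~\ref{thm:push}) and van der Corput's
inequality (Lemma~\ref{lem:vdc}). Structure theory for nilsystems enters only
in the last assertion of Theorem~\ref{thm:A}(2) and in
Corollary~\ref{cor:dense}.

Section~\ref{sec:prelim} contains preliminaries. Theorem~\ref{thm:A} is proved
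in Section~\ref{sec:semi}, Theorems~\ref{thm:B} and \ref{thm:C} in
Section~\ref{sec:groups}, and Theorems~\ref{thm:D} and \ref{thm:E} in
Section~\ref{sec:comm}. We close with two questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ultrafilters and patterns}

We use the following standard facts \cite[Chapters 1, 2, 4, and 19]{HS}. The
Stone--\v Cech compactification $\beta S$ is a compact right-topological
semigroup. It acts on every $S$-system, compatibly with factor maps, and
$(\beta S)x=\overline{Sx}$.
\begin{enumerate}
\item An idempotent $u$ of a compact right-topological semigroup $E$ is
\emph{minimal} if it lies in a minimal left ideal. This holds if and only if
$uEu$ contains no other idempotent, and if and only if $uEu$ is a group.
\item If $I$ is a minimal left ideal and $u\in I$ is idempotent, then $pu=p$
for all $p\in I$.
\item A uniformly recurrent point is fixed by some idempotent in each minimal
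left ideal of $\beta S$. This applies to every point of a minimal system.
\item If $x$ and $y$ are proximal, then $ux=uy$ for some minimal idempotent
$u\in\beta S$.
\end{enumerate}
Given a minimal idempotent $u\in\beta S$, write $\cG=u(\beta S)u$. For a
pattern $H\subseteq S^J$, let $E_H$ be the closure of $H$ in $(\beta S)^J$, and
put $L_H=\mathbf uE_H\mathbf u$. Left multiplication by each element of $H$ is
continuous, so $E_H$ is a semigroup. It contains $\mathbf p$ for every
$p\in\beta S$.

The argument for the next lemma is due to Ellis, Furstenberg and Katznelson,
and Glasner; see \cite{FKa,Gl94,Gl14}.

\begin{lemma}\label{lem:min}
Let $H\subseteq S^J$ be a pattern. The set $L_H$ is a subgroup of $\cG^J$ that
contains the constant tuples. If $X$ is a minimal $S$-system, then
$\Omega_H(X)$ is a minimal $H$-system, and $\Omega_H(X)=E_H\mathbf x$ for every
$x\in X$.
\end{lemma}

\begin{proof}
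The set $L_H$ lies in the group $\cG^J$, so its only idempotent is
$\mathbf u$. It is therefore a group, by the first fact above. The set
$E_H\mathbf x=\overline{H\mathbf x}$ is closed and $H$-invariant, and it
contains all constant tuples because $X$ is minimal. Hence it equals
$\Omega_H(X)$. Now choose $x$ with $ux=x$. For $\omega=e\mathbf x$ with
$e\in E_H$, we have
$\mathbf x=(\mathbf ue\mathbf u)^{-1}\omega\in E_H\omega$. Thus the $H$-orbit
of $\omega$ is dense in $\Omega_H(X)$.
\end{proof}

In a minimal action of a commutative semigroup, every element acts
surjectively, since its image is closed and invariant. We will apply this to
$\Omega_H(X)$ when $H$ is commutative.

\subsection{Dual sets}

The following lemma is classical.

\begin{lemma}\label{lem:semiopen}
Let $\pi:W\to X$ be a factor map of minimal $G$-systems and $O\subseteq W$ be
open. The set $O\cap\pi^{-1}(\interior\pi O)$ is dense in $O$. In particular,
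$\interior\pi O\approx\pi O$.
\end{lemma}

\begin{proof}
A non-empty open set $O'\subseteq O$ contains a closed set $K$ with non-empty
interior. Finitely many translates of $K$ cover $W$, so finitely many
translates of the closed set $\pi K$ cover $X$. Thus $\pi K$ has non-empty
interior, and $O'$ meets $\pi^{-1}(\interior\pi O)$.
\end{proof}

Let $D$ be the dual set in \eqref{eq:dual}. An open set $U_i$ meets $D$ if and
only if $\Omega_P(X)$ meets $\prod_{j\in J}U_j$. Consequently,
\begin{equation}\label{eq:proj}
 D\approx\{\omega_i\mid\omega\in\Omega_P(X),\
 \omega_j\in U_j\text{ for all }j\ne i\}.
\end{equation}
Given a family $\cD$ of open sets, the \emph{hull} of an open set $U$ is the
open set
\[
 \widehat U=X\setminus
 \overline{\textstyle\bigcup\{D'\in\cD\mid D'\cap U=\emptyset\}}\ \supseteq\ U.
\]

\begin{lemma}\label{lem:char}
Let $X$ be a minimal $G$-system and $P\subseteq G^{\{0,\dots,k\}}$.
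\begin{enumerate}
\item A family $\cD$ is characteristic for $P$ at $i$ if and only if, for every
open $U$, each dual set at $i$ that meets $\widehat U$ also meets $U$.
\item Let $\pi:X\to Y$ be characteristic for $P$. For open sets $U_j$, the
space $\Omega_P(X)$ meets $\prod_jU_j$ if and only if $\Omega_P(Y)$ meets
$\prod_j\interior\pi U_j$. If $\pi$ is open, then $\Omega_P(X)$ is the preimage
of $\Omega_P(Y)$.
\item If $X$ is metrizable, then for all $x$ in a residual set, the closure of
$\{(h_jh_0^{-1}x)_j\mid h\in P\}$ is $\{\omega\in\Omega_P(X)\mid\omega_0=x\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Suppose $D\approx\bigcup_\alpha D_\alpha$ with $D_\alpha\in\cD$. If $D$
misses $U$, then so does each $D_\alpha$, and hence $D$ misses $\widehat U$.
For the converse, take $U=X\setminus\overline D$. Then $D$ misses
$\widehat U$, which says that
$D\approx\bigcup\{D'\in\cD\mid D'\subseteq\overline D\}$.

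2. If $\bigcap_jh_j^{-1}U_j\ne\emptyset$, then its image has non-empty
interior, so $\bigcap_jh_j^{-1}\interior\pi U_j\neq\emptyset$. Conversely,
suppose that $\Omega_P(X)$ meets $\prod_j\pi^{-1}\interior\pi U_j$. If a dual
set $D\approx\pi^{-1}O$ meets $\pi^{-1}\interior\pi U_i$, then $O$ meets
$\pi U_i$, so $D$ meets $U_i$. We may therefore replace the sides of the box by
the sets $U_j$, one at a time. The last assertion follows because
$\Omega_P(X)$ is closed.

3. Fix a countable base for $X$. Remove from $X$ the boundaries of the dual
sets at $0$ formed from basic open sets. These boundaries are nowhere dense,
and the remaining points have the stated property by \eqref{eq:proj}.
\end{proof}

\section{Regional proximality for semigroup actions}\label{sec:semi}

In this section $k=d+1$ and $V=\{0,1\}^k$. Fix any minimal idempotent
$u\in\beta S$. Put $C=C(S,\dots,S)$, $E=E_C$, and $L=L_C$. For tuples in
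$\cG^V$, the identity in the notation $g^F$ is $u$.

\subsection{The corner group}

Define
\[
 N=\{g\in\cG\mid g^{\{\one\}}\in L\}.
\]
By Lemma~\ref{lem:min}, $N$ is a normal subgroup of $\cG$.

Let $r_j:V\to V$ set the $j$th coordinate to $0$. Composition with $r_j$ sends
each generator of a cube pattern to itself or to a constant tuple. It therefore
preserves the cube pattern, its closure, and the associated group. For $\ell$
in that group, put
\[
 \partial_j\ell=\ell\cdot(\ell\circ r_j)^{-1},\qquad
 \partial\ell=\partial_k\cdots\partial_1\ell .
\]
The tuple $\partial_j\ell$ is trivial on $\{\eps_j=0\}$. It is also trivial on
each facet $\{\eps_i=0\}$ on which $\ell$ is trivial. Hence $\partial\ell$ is
trivial away from $\one$. Since $r_j$ never takes the value $\one$, we also
have
\begin{equation}\label{eq:peel}
 (\partial\ell)_\one\in\ell_\one\cdot
 \langle\ell_\eps\mid\eps\ne\one\rangle .
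\end{equation}

\begin{theorem}\label{thm:corner}
Let $X$ be a minimal $S$-system and $x,y\in X$. The following are equivalent:
\begin{enumerate}
\item $(x,y)\in\NRP^{[d]}$;
\item $uy\in Nux$;
\item $(x,\dots,x,y)=e\mathbf x$ for some $e\in E$ that is constant on
$V\setminus\{\one\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume 1, and put $z=ux$. By Lemma~\ref{lem:min}, there is $\ell\in L$ with
$(ux,\dots,ux,uy)=\ell\mathbf z$. For $\eps\ne\one$, the element $\ell_\eps$
fixes $z$. By \eqref{eq:peel}, the element $(\partial\ell)_\one\in N$ sends $z$
to $\ell_\one z=uy$. This gives 2.

Assume 2, and write $uy=nux$ with $n\in N$. Choose idempotents $v,w$ in the
minimal left ideal containing $u$ such that $vx=x$ and $wy=y$. Let
$v_j\in E$ be the tuple equal to $v$ on $\{\eps_j=0\}$ and to the identity of
$S$ elsewhere. Since $vw=vu=v$, the element
\[
 e=v_1\cdots v_k\,\mathbf w\,n^{\{\one\}}\in E
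\]
equals $(v,\dots,v,wn)$. Also $wnx=wnux=wuy=y$. This gives 3, which plainly
implies 1.
\end{proof}

\subsection{A proof of Theorem A}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
1. The relation is closed and invariant by its definition. Condition 2 of
Theorem~\ref{thm:corner} defines an equivalence relation, because $N$ is a
group. As $u$ is arbitrary, every proximal pair belongs to the relation.

2. A factor map $\pi:X\to Y$ clearly sends $\NRP^{[d]}_X$ into
$\NRP^{[d]}_Y$. Suppose that $y,y'\in Y$ satisfy $uy'=nuy$ with $n\in N$.
Choose $x\in\pi^{-1}y$ and an idempotent $w\in(\beta S)u$ with $wy'=y'$. Then
$x'=wnux$ satisfies $\pi x'=y'$ and $ux'=nux$. So the map on relations is onto.
It follows that $Y=X/\NRP^{[d]}$ is the largest factor on which the relation is
trivial.

By Theorem~\ref{thm:corner}, $(y,uy)\in\NRP^{[d]}_Y$ for every $y\in Y$, so $u$
acts on $Y$ as the identity. Thus $s\in S$ acts on $Y$ as $usu\in\cG$, which is
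invertible. In the same way, each $c\in C$ acts on $Q(Y)$ as an element of $L$,
and hence bijectively. So $Q(Y)$ does not change if we replace $S$ by the group
of homeomorphisms that it generates. Finally, a minimal action of a finitely
generated group with trivial $\NRP^{[d]}$ is an inverse limit of $d$-step
nilsystems \cite{GGY,GMV}. (It suffices to know this for metrizable systems. An
action of a countable group is an inverse limit of metrizable factors, and
these inherit the triviality of the relation.)

3. For $s=(s_1,s_2,\dots)$, write $s^\eps=\prod_js_j^{\eps_j}$. The $s_j$ are
taken in the original semigroup, before an identity is adjoined. Recall that
$(x,y)\in\RP^{[d]}$ means that there are $x',y'$ arbitrarily close to $x,y$ and
elements $s_1,\dots,s_d$ for which all pairs $(s^\eps x',s^\eps y')$,
$\eps\in\{0,1\}^d\setminus\{\zero\}$, are arbitrarily close to the diagonal.

We first claim that the tuples $(s^\eps z)_{\eps\in V}$, with $z\in X$, are
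dense in $Q(X)$. Let $Q^+$ be their closure. Let $C^+$ be the pattern generated
by the constants and the tuples $t^F$ with $F=\{\eps_j=1\}$ for some $j$. By
Lemma~\ref{lem:min}, $Q^+=\Omega_{C^+}(X)$ is a minimal $C^+$-system. By
commutativity, $t^FQ^+=Q^+$ for these facets. Therefore
$t^{V\setminus F}Q^+=\mathbf tQ^+\subseteq Q^+$. So $Q^+$ is $C$-invariant,
which proves the claim.

Let $(x,y)\in\NRP^{[d]}$. After a reflection, $Q(X)$ contains the tuple with
$y$ at $\zero$ and $x$ elsewhere. Approximate it by $(s^\eps y')_{\eps\in V}$,
and put $x'=s_ky'$. This shows that $(x,y)\in\RP^{[d]}$.

Conversely, let $(x,y)\in\RP^{[d]}$. By minimality, we may take $y'$ of the
form $s_kx'$ in the definition. Pass to a limit and reflect the first $d$
coordinates. This gives $q\in Q(X)$ with
\[
 q_{(\one,0)}=x,\qquad q_{(\one,1)}=y,\qquad
 q_{(\eps,0)}=q_{(\eps,1)}\quad\text{for }\eps\in\{0,1\}^d\setminus\{\one\}.
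\]
Write $\mathbf uq=\ell\mathbf z$ with $\ell\in L$ and $uz=z$, and put
$g=\ell_{(\one,0)}$. Then
$\mathbf g(\ell\circ r_k)^{-1}\ell\mathbf z=(ux,\dots,ux,uy)$. So
$(ux,uy)\in\NRP^{[d]}$, and $(x,y)\in\NRP^{[d]}$ by Theorem~\ref{thm:corner}.

4. Index the coordinates of $H$ by $J=\{0,\dots,k\}$, and put
$H_j=\{h\in H\mid h_j=1\}$. We claim that $N^J\subseteq L_H$. Form the cube
pattern $\widetilde C=C(H_1,\dots,H_k)\subseteq H^V$, and regard it as a
pattern in $S^{J\times V}$. Inspecting generators shows that:
\begin{itemize}
\item its projection to $\{0\}\times V$ is $C$, by the hypothesis on $H$;
\item its projection to $J\times\{\one\}$ is $H$;
\item for $j\ge1$, the entry at $(j,\eps)$ of each element is independent of
$\eps_j$.
\end{itemize}
By compactness, the same three statements hold for $L_{\widetilde C}$, with $L$
and $L_H$ in place of $C$ and $H$. Given $n\in N$, lift $n^{\{\one\}}\in L$ to
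$\ell\in L_{\widetilde C}$. Then $\partial\ell$ is again a lift of
$n^{\{\one\}}$, and it is trivial away from $J\times\{\one\}$. By the third
statement, it is also trivial at $(j,\one)$ for $j\ge1$. By the second,
$(n,u,\dots,u)\in L_H$. The other coordinates are handled in the same way,
which proves the claim.

Now let $\omega\in X^J$ be uniformly recurrent, and choose $u$ so that
$\mathbf u\omega=\omega$. Suppose that the image of $\omega$ lies in
$\Omega_H(X/\NRP^{[d]})$. Some $\omega'\in\Omega_H(X)$ has the same image.
Theorem~\ref{thm:corner} gives
$\omega\in N^J\omega'\subseteq L_H\omega'\subseteq\Omega_H(X)$. The converse is
immediate.
\end{proof}

\begin{example}\label{ex:free}
Let the free semigroup on $a,b$ act on $X=\{a,b\}$, each generator acting as
the corresponding constant map. The system is minimal and proximal, so every
quotient $X/\NRP^{[d]}$ is a point. The pattern $H=C(S,S)$ projects onto each
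pair of coordinates. Yet every tuple in $\Omega_H(X)$ is constant on some edge
of the square, so $\Omega_H(X)\ne X^4$. Thus uniform recurrence cannot be
dropped from Theorem~\ref{thm:A}(4).
\end{example}

\section{Characteristic factors for group actions}\label{sec:groups}

\subsection{Images of cubic dual sets}

The next theorem is the central step of the paper. It shows that a factor map
sends a cubic dual set to a union of cubic dual sets, up to closure. The proof
moves the sides of a box down to the factor, one direction at a time.

\begin{theorem}\label{thm:push}
Let $\Gamma$ be a group with normal subgroups $\Gamma_1,\dots,\Gamma_k$, and
let $\pi:W\to X$ be a factor map of minimal $\Gamma$-systems. Put
$C=C(\Gamma_1,\dots,\Gamma_k)$. For any open sets $O_\eps\subseteq W$,
$\eps\in V\setminus\{\zero\}$, the set
\[
 \operatorname{sh}(O)=\{\pi w_\zero\mid w\in\Omega_C(W),\
 w_\eps\in O_\eps\text{ for all }\eps\ne\zero\}
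\]
has the same closure as a union of cubic dual sets of $X$ along
$\Gamma_1,\dots,\Gamma_k$.
\end{theorem}

\begin{proof}
Call $O=(O_\eps)_{\eps\ne\zero}$ a \emph{box} and $\operatorname{sh}(O)$ its
\emph{shadow}. Say that $O$ has \emph{level $j$} if $O_\eps$ is the preimage of
an open subset of $X$ whenever $\eps_{j+1}=\dots=\eps_k=0$. Every box has level
$0$. The map $\pi$ sends $\Omega_C(W)$ onto $\Omega_C(X)$. So, by
\eqref{eq:proj}, the shadow of a box of level $k$ has the same closure as a
cubic dual set of $X$. Since $\approx$ respects arbitrary unions, it suffices
to prove the following for $1\le j\le k$: \emph{the shadow of a box of level
$j-1$ has the same closure as a union of shadows of boxes of level $j$.}

Split $V$ into its two facets in direction $j$, and identify each with
$V'=\{0,1\}^{\{1,\dots,k\}\setminus\{j\}}$. Let $C'\subseteq\Gamma^{V'}$ be the
cube pattern of the groups $\Gamma_i$, $i\ne j$, and put $Z=\Omega_{C'}(W)$.
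Let $M$ be the normal closure in $C'$ of the constant tuples with entries in
$\Gamma_j$. Comparing generators gives
\[
 C=\{(c,mc)\mid c\in C',\ m\in M\}.
\]
Hence $\Omega_C(W)$ is the closure of $\{(z,mz)\mid z\in Z,\ m\in M\}$. For
open sets $A,B\subseteq Z$, this means that
\begin{equation}\label{eq:facets}
 \Omega_C(W)\cap(A\times B)\ne\emptyset
 \quad\Longleftrightarrow\quad MA\cap B\ne\emptyset .
\end{equation}

Let $\rho$ be the map on $Z$ that applies $\pi$ at the vertices $\eps\in V'$
with $\eps_{j+1}=\dots=\eps_k=0$ and leaves the other entries unchanged. By
Lemma~\ref{lem:min}, $\rho:Z\to\rho Z$ is a factor map of minimal
$C'$-systems.

Now let $O$ have level $j-1$. Let $B\subseteq Z$ be the open set cut out by the
sides of $O$ on the facet $\{\eps_j=1\}$, and put
\[
 B^*=\rho^{-1}(\interior\rho B),
\]
where the interior is taken in $\rho Z$. For open $U\subseteq X$, let
$A_U\subseteq Z$ be cut out by the sides of $O$ on $\{\eps_j=0\}$, together
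with the condition $\pi z_\zero\in U$. Because $O$ has level $j-1$, the set
$A_U$ is the preimage under $\rho$ of an open subset of $\rho Z$. The same is
then true of $MA_U$. By Lemma~\ref{lem:semiopen}, an open subset of $\rho Z$
meets $\rho B$ if and only if it meets $\interior\rho B$. Together with
\eqref{eq:facets}, this gives
\begin{align*}
 U\cap\operatorname{sh}(O)\ne\emptyset
 &\Longleftrightarrow MA_U\cap B\ne\emptyset
 \Longleftrightarrow MA_U\cap B^*\ne\emptyset\\
 &\Longleftrightarrow \Omega_C(W)\cap(A_U\times B^*)\ne\emptyset .
\end{align*}

The set $\interior\rho B$ is a union of basic open sets of the product topology
on $\rho Z$. Thus $B^*$ is a union of sets $B_\alpha$, each cut out of $Z$ by
open sides. At the vertices where $\rho$ applies $\pi$, these sides are
preimages of open subsets of $X$. Let $O^\alpha$ be the box that has the sides
of $O$ on $\{\eps_j=0\}$ and the sides of $B_\alpha$ on $\{\eps_j=1\}$. It has
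level $j$. The equivalences above say that $\operatorname{sh}(O)$ and
$\bigcup_\alpha\operatorname{sh}(O^\alpha)$ meet the same open sets, so they
have the same closure.
\end{proof}

\subsection{A proof of Theorem B}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We apply Theorem~\ref{thm:push} with
\[
 \Gamma=H,\qquad \Gamma_j=\{h\in H\mid h_j=1\},\qquad
 W=\Omega_H(X),\qquad \pi\omega=\omega_0 .
\]
Here $H$ acts on $X$ through $h\mapsto h_0$, and $W$ is minimal by
Lemma~\ref{lem:min}. The map $h\mapsto h_0$ sends $H$ onto $G$ and $\Gamma_j$
onto $G_{0j}$. So the cubic dual sets of $X$ along $\Gamma_1,\dots,\Gamma_k$
are exactly those along $G_{01},\dots,G_{0k}$.

Let $U_1,\dots,U_k\subseteq X$ be open, and let $D$ be their dual set at $0$.
Write $e_j\in V$ for the $j$th unit vector. Define a box by
$O_{e_j}=\{\omega\in W\mid\omega_j\in U_j\}$, with all other sides equal to
$W$. The group $\Gamma_j$ does not move the $j$th coordinate of a point of $W$.
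So the identity $(w_{e_j})_j=(w_\zero)_j$ is preserved by every generator of
$C(\Gamma_1,\dots,\Gamma_k)$, and it holds for every cube $w$ over $W$. Since
constant tuples are cubes, we obtain
\[
 \operatorname{sh}(O)=\{\omega_0\mid\omega\in W,\
 \omega_j\in U_j\text{ for }1\le j\le k\}.
\]
By \eqref{eq:proj}, $\operatorname{sh}(O)\approx D$. Theorem~\ref{thm:push}
completes the proof.
\end{proof}

\subsection{A proof of Theorem C}

\begin{lemma}\label{lem:nil}
Let $X$ be a minimal $G$-system, $k\ge2$, and $G_1,\dots,G_k$ be subgroups of
$G$. Suppose that all $G_j$ equal $G$, or that $G$ is abelian and each $G_j$
has finite index or is transitive on $X$. Then
$\pi:X\to X/\NRP^{[k-1]}$ is characteristic for $C=C(G_1,\dots,G_k)$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:cornerin}
 (x,y)\in\NRP^{[k-1]}\quad\Longrightarrow\quad(x,\dots,x,y)\in\Omega_C(X).
\end{equation}
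If all $G_j$ equal $G$, this is the definition. So let $G$ be abelian. With
$C'$ as in the proof of Theorem~\ref{thm:push}, the space $\Omega_C(X)$ is the
closure of
\[
 \{(c\mathbf x,c\mathbf{x'})\mid c\in C',\ x\in X,\ x'\in G_jx\}.
\]
If $G_j$ is transitive, the pairs $(x,x')$ that occur here are dense in $X^2$.
Replacing $G_j$ by $G$ therefore leaves $\Omega_C(X)$ unchanged. In proving
\eqref{eq:cornerin}, we may thus assume that $G_0=\bigcap_jG_j$ has finite
index.

By Theorem~\ref{thm:corner}, $(x,\dots,x,y)=e\mathbf x$, where $e$ is constant
away from $\one$ and is a limit of tuples
$c=(a+\eps_1g_1+\dots+\eps_kg_k)_\eps$ with $a,g_j\in G$. The quotient map
$G\to G/G_0$ extends continuously to $\beta G$. So, for $c$ close to $e$, the
entries of $c$ away from $\one$ are congruent modulo $G_0$. As $k\ge2$, no unit
vector equals $\one$. Hence all $g_j$ lie in $G_0$, and $c\in C$. This proves
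\eqref{eq:cornerin}.

Let $D$ be the dual set of $C$ at $\one$ formed from open sets $U_\eps$. Let
$x\in D$ and $\pi y=\pi x$. There is $c\in C$ such that $c_\one$ is the
identity and $c_\eps x\in U_\eps$ for all $\eps\ne\one$. Apply $c$ to the tuple
in \eqref{eq:cornerin}. By \eqref{eq:proj}, we get $y\in\overline D$. Hence
$\pi^{-1}\pi D\subseteq\overline D$, and Lemma~\ref{lem:semiopen} gives
$D\approx\pi^{-1}(\interior\pi D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Apply Theorem~\ref{thm:B} and Lemma~\ref{lem:nil} at each coordinate.
\end{proof}

Theorem~\ref{thm:C} also gives the formulation used in \cite{GHSWY}. There, the
map $X\to X/\NRP^{[k-1]}$ is lifted to an open factor map $X^*\to Y^*$ between
almost one-to-one extensions. By Theorem~\ref{thm:A}(1) and (2), a proximal
extension does not change the quotient by $\NRP^{[k-1]}$. So $Y^*$ lies above
$X^*/\NRP^{[k-1]}$, and it is characteristic by Theorem~\ref{thm:C} applied to
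$X^*$. In the metrizable case, Lemma~\ref{lem:char}(2) and (3) then show that
the orbit closure of a generic diagonal point is saturated over $Y^*$ in the
coordinates $1,\dots,k$.

The natural extension of \cite{BDGL} carries the theorem over to commutative
semigroups.

\begin{corollary}\label{cor:comm}
Let $S$ be a commutative semigroup with Grothendieck group $G$. Let $X$ be a
minimal $S$-system and $H\subseteq S^{\{0,\dots,k\}}$ be a pattern, $k\ge2$.
Let $H^\pm$ be the group generated by the image of $H$ in $G^{k+1}$, and
suppose that its groups $G_{ij}$ have finite index. Then the conclusions of
Lemma~\ref{lem:char}(2) hold for $H$ and the factor $X\to X/\NRP^{[k-1]}$.
\end{corollary}

\begin{proof}
Let $W\to X$ be the natural extension \cite[Theorem D and Section 6]{BDGL}. It
is a minimal $S$-system whose action extends to $G$. Its points are the
$S$-equivariant maps $G\to X$, and the factor map is evaluation at the
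identity. Two points in one fiber agree on the image of $S$, which contains a
translate of each finite subset of $G$ by an element of $S$. They are therefore
proximal, and $W/\NRP^{[k-1]}=X/\NRP^{[k-1]}$.

By Lemma~\ref{lem:min} and commutativity, $H$ acts surjectively on
$\Omega_H(W)$. Hence $\Omega_H(W)=\Omega_{H^\pm}(W)$. The same argument for the
cube pattern shows that $S$ and $G$ define the same relation $\NRP^{[k-1]}$ on
$W$. Now apply Theorem~\ref{thm:C} and Lemma~\ref{lem:char}(2) to the preimages
in $W$ of the given open sets.
\end{proof}

\section{Commuting transformations}\label{sec:comm}

\subsection{A topological van der Corput lemma}

Let $X$ be a minimal $\Z^r$-system. Let $\cD$ be the family in
Theorem~\ref{thm:D}(1), and take hulls with respect to $\cD$. A
\emph{polynomial} is a polynomial map $\Z\to\Z^r$. A \emph{marked family} is a
pair $(R,p)$, where $R$ is a finite set of at least two polynomials, $p\in R$,
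and $p-q$ is non-constant for all $q\in R\setminus\{p\}$. We call it
\emph{good} if, for all open sets $U_q\subseteq X$, $q\in R$,
\begin{equation}\label{eq:good}
 \bigcup_{n\in\Z}\Big(T^{-p(n)}\widehat{U_p}\cap
 \bigcap_{q\ne p}T^{-q(n)}U_q\Big)\ne\emptyset
 \quad\Longrightarrow\quad
 \bigcup_{n\in\Z}\ \bigcap_{q\in R}T^{-q(n)}U_q\ne\emptyset .
\end{equation}
Subtracting one polynomial from all members of $R$ does not affect goodness.

We need the polynomial van der Waerden theorem of Bergelson and Leibman
\cite{BL} in the following form. If $A\subseteq X$ is non-empty and open, and
$f_1,\dots,f_l$ are polynomials that vanish at $0$, then
$A\cap\bigcap_iT^{-f_i(h)}A\ne\emptyset$ for infinitely many $h\in\N$. This
follows from the coloring form of their theorem, without metrizability: color
an orbit according to a finite cover of $X$ by translates of $A$.

\begin{lemma}\label{lem:vdc}
Let $(R,p)$ be a marked family with $\deg p\ge2$, and let $R^+$ be the set of
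non-constant members of $R$. For integers $h>K\ge0$, put
\[
 R_{K,h}=\{q(\cdot+m)\mid q\in R^+,\ |m|\le K\text{ or }m=h\}.
\]
For each $K$, the pair $(R_{K,h},p(\cdot+h))$ is a marked family for all large
$h$. If, for each $K$, it is good for all large $h$, then $(R,p)$ is good.
\end{lemma}

\begin{proof}
Since $\deg p\ge2$, distinct shifts of $p$ have non-constant difference. So,
for fixed $q$ and $m$, the polynomial $p(\cdot+h)-q(\cdot+m)$ is constant for
at most one $h$. This proves the first assertion.

Suppose that the left side of \eqref{eq:good} is non-empty. Choose $n_0$ for
which the open set
\[
 A=T^{-p(n_0)}\widehat{U_p}\cap\bigcap_{q\ne p}T^{-q(n_0)}U_q
\]
is non-empty. For $x\in X$ and $n\in\Z$, define
\[
 y(x,n)=\big(T^{q(n+m)}x\big)_{q\in R^+,\,m\in\Z}\in X^{R^+\times\Z}.
\]
For $B\subseteq X$, let $Z_B$ be the closure of $y(B\times\Z)$, and put
$Z=Z_X$. The shift in the index $m$ is a homeomorphism of $Z$. It sends
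$y(x,n)$ to $y(x,n+1)$, so it maps $Z_A$ onto itself. The group $\Z^r$ acts on
$Z$ coordinatewise, and $T^vZ_A=Z_{T^vA}$.

Finitely many translates of $A$ cover $X$. Hence finitely many translates of
the closed set $Z_A$ cover $Z$, and $Z_A$ has non-empty interior in $Z$. This
interior contains a point $y(x_1,n)$ with $x_1\in A$. It is shift-invariant, so
it also contains $y(x_1,n_0)$. We can therefore choose $K$ and an open box
$O\subseteq X^{R^+\times\Z}$, restricting only the coordinates with $|m|\le K$,
such that
\[
 y(x_1,n_0)\in O\qquad\text{and}\qquad O\cap Z\subseteq Z_A .
\]

Apply the polynomial van der Waerden theorem to the non-empty open set
$\{x\in A\mid y(x,n_0)\in O\}$ and the polynomials $q(n_0+\cdot)-q(n_0)$. For
arbitrarily large $h$, we obtain $x_2\in X$ with
\[
 y(x_2,n_0)\in O,\qquad T^{p(n_0+h)}x_2\in\widehat{U_p},\qquad
 T^{q(n_0+h)}x_2\in U_q\quad(q\in R^+\setminus\{p\}).
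\]
These conditions prescribe an open set for each member of $R_{K,h}$. If a
polynomial occurs more than once, we intersect its sets. For large $h$, the
marked polynomial $p(\cdot+h)$ occurs only once. Since
$(R_{K,h},p(\cdot+h))$ is good, there are $x_3\in X$ and $n\in\Z$ with
\[
 y(x_3,n)\in O,\qquad T^{q(n+h)}x_3\in U_q\quad(q\in R^+).
\]

The first condition gives $y(x_3,n)\in Z_A$. The others are open conditions on
$y(x_3,n)$. So there are $x_4\in A$ and $n'\in\Z$ with
$T^{q(n'+h)}x_4\in U_q$ for all $q\in R^+$. The same holds for every constant
$q\in R$, because $x_4\in A$. Thus the right side of \eqref{eq:good} is
non-empty.
\end{proof}

\subsection{A proof of Theorem D}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
1. By Lemma~\ref{lem:char}(1), it suffices to show that every marked family
$(R,p)$ is good. Let $\delta$ be the largest degree of a difference of two
members of $R$. Call $b\in R$ a \emph{base} if $\deg(p-b)=\delta$. A base
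exists, since $q-q'=(p-q')-(p-q)$. The \emph{weight} of $R$ at $b$ is
$(w_\delta,\dots,w_1)$, where $w_e$ is the number of distinct leading
coefficients among the polynomials $q-b$, $q\in R$, of degree $e$. We use
induction on $\delta$ and, for fixed $\delta$, on the lexicographically least
weight at a base.

Suppose $\delta=1$. Subtract $p$, and absorb the constant terms into the sets
$U_q$. The remaining polynomials have the form $n\mapsto nv_j$ with
$v_j\ne0$. The dual sets at $p$ are then the dual sets at $0$ of the pattern
\[
 \{(a,a+nv_1,\dots,a+nv_l)\mid a\in\Z^r,\ n\in\Z\},
\]
for which $G_{0j}=\Z v_j$. By Theorem~\ref{thm:B} and
Lemma~\ref{lem:char}(1), the family is good.

Suppose $\delta\ge2$. Subtract a base of least weight, so that this base is $0$
and $\deg p=\delta$. By Lemma~\ref{lem:vdc}, it is enough to check that each
marked family $(R',p')=(R_{K,h},p(\cdot+h))$ comes earlier in the induction.
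Shifting preserves leading terms, so $R'$ and $R^+$ have the same set of
leading terms. If all differences in $R'$ have degree less than $\delta$, we
are done.

Otherwise, choose $b'\in R'$ of least degree, say $e$. If $e=\delta$, choose it
with leading coefficient different from that of $p'$. This is possible because
some difference in $R'$ has degree $\delta$. In either case, $b'$ is a base of
$(R',p')$. Compared with the weight of $R$ at $0$, the weight of $R'$ at $b'$
has the same entries in degrees above $e$, and its entry in degree $e$ is
smaller by one. This completes the induction.

2. A cubic dual set of dimension one is also a cubic dual set of dimension two:
repeat the direction, and place $X$ at the new vertices. Under either
hypothesis, every non-trivial cyclic subgroup has finite index or is
transitive. By Lemma~\ref{lem:nil}, each member of $\cD$ has the same closure
as the preimage of an open subset of some $X/\NRP^{[d]}$. It is therefore also
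of this form for $X/\NRP^{[\infty]}$. Now apply part 1.
\end{proof}

For a single transformation, the following consequence is due to Qiu
\cite{Qiu}. We use a theorem of Frantzikinakis and Kuca \cite{FKu}: if
$T_1,\dots,T_k$ are commuting, totally ergodic, measure-preserving
transformations and $f_1,\dots,f_k\in\Z[n]$ are linearly independent with zero
constant terms, then the averages of $\prod_jT_j^{f_j(n)}\varphi_j$ converge in
$L^2$ to $\prod_j\int\varphi_j$ for all bounded measurable $\varphi_j$.

\begin{corollary}\label{cor:dense}
Let $X$ be a minimal metrizable $\Z^r$-system in which $T^v$ is transitive for
all $v\ne0$. Let $v_1,\dots,v_k\in\Z^r$ be non-zero, and let
$f_1,\dots,f_k\in\Z[n]$ be linearly independent with zero constant terms. For
all $x$ in a residual set, the sequence
$(T^{f_1(n)v_1}x,\dots,T^{f_k(n)v_k}x)_{n\in\Z}$ is dense in $X^k$.
\end{corollary}

\begin{proof}
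Let $P$ be given by the polynomials $0,f_1v_1,\dots,f_kv_k$. By
Theorem~\ref{thm:A}(2), $Y=X/\NRP^{[\infty]}$ is an inverse limit of
nilsystems. On each of them, every $T^v$ with $v\ne0$ is a transitive
nilrotation, and so it is ergodic for Haar measure. That measure has full
support. Applying the theorem just quoted to indicators of open sets gives
$\Omega_P(Y)=Y^{k+1}$. By Theorem~\ref{thm:D}(2) and Lemma~\ref{lem:char}(2),
$\Omega_P(X)=X^{k+1}$. The conclusion follows from Lemma~\ref{lem:char}(3).
\end{proof}

\subsection{Pleasant extensions: a proof of Theorem E}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Let $H$ be the pattern in the statement. The tuples
$\eta_j=(e_l-e_j)_{l=0}^k$, $0\le j\le k$, form a basis of the free abelian
group $H$, and the $j$th entry of $\eta_j$ is zero. Let $H^{(i)}$ be generated
by the $\eta_j$ with $j\ne i$. The $i$th coordinate gives an isomorphism
$H^{(i)}\to\Z^k$ that sends $\eta_j$ to $e_i-e_j$.

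Choose a sequence $(i_m)_{m\ge0}$ that takes each value in $\{0,\dots,k\}$
infinitely often, and put $X_0=X$. Given $X_m$, put $i=i_m$, and let $X_{m+1}$
be a minimal $H^{(i)}$-subsystem of $\Omega_H(X_m)$. Through the isomorphism
above, $X_{m+1}$ is a minimal $\Z^k$-system, and $\omega\mapsto\omega_i$ is a
factor map onto $X_m$. It has two further properties.
\begin{enumerate}
\item[(a)] For $n\in\Z$ and $j\ne i$, the continuous map
$\omega\mapsto(\eta_i^n\omega)_j$ from $X_{m+1}$ to $X_m$ is invariant under
$T^{e_i-e_j}$. This is because $\eta_j$ commutes with $\eta_i$ and does not
move the $j$th coordinate.
\item[(b)] The set $\bigcup_n\eta_i^nX_{m+1}$ is dense in $\Omega_H(X_m)$. This
is because it is $H$-invariant and $\Omega_H(X_m)$ is minimal, by
Lemma~\ref{lem:min}.
\end{enumerate}
Let $\widetilde X$ be the inverse limit, with projections $\theta_m$ to $X_m$.
It is minimal, and it is metrizable if $X$ is. Fix $i$, and let
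$\phi:\widetilde X\to Y$ be the factor in the statement.

Call the preimage of an open set under some $\theta_m$ a \emph{cylinder}. Every
dual set is a union of dual sets formed from cylinders. So it suffices to treat
the dual set $D$ at $i$ formed from cylinders $\widetilde U_j$, $j\ne i$. Let
$\widetilde U_i$ be a cylinder that meets $D$. We will find the preimage under
$\phi$ of an open set that meets $\widetilde U_i$ and lies in $\overline D$.
The union of these preimages, over all $\widetilde U_i$, then has the same
closure as $D$.

Choose $m$ with $i_m=i$, so large that $\widetilde U_j=\theta_m^{-1}U_j$ for
all $0\le j\le k$, with $U_j\subseteq X_m$ open. Then $D=\theta_m^{-1}D_m$ for
the corresponding dual set $D_m\subseteq X_m$, and $\Omega_H(X_m)$ meets
$\prod_jU_j$. By (b), there is $n$ such that $\eta_i^nX_{m+1}$ meets
$\prod_jU_j$. Put
\[
 B=\theta_{m+1}^{-1}\{\omega\in X_{m+1}\mid
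 (\eta_i^n\omega)_j\in U_j\text{ for all }j\ne i\}.
\]
By (a), $B$ is the preimage under $\phi$ of an open set. The element $\eta_i$
does not move the $i$th coordinate. So $B$ meets $\widetilde U_i$, and
$\theta_mB\subseteq\overline{D_m}$ by \eqref{eq:proj}. By
Lemma~\ref{lem:semiopen}, each non-empty open subset of $B$ has an image in
$X_m$ with non-empty interior, and this image must meet $D_m$. Hence
$B\subseteq\overline D$, as required.
\end{proof}

\section{Further directions}

Theorem~\ref{thm:B} uses cubes of dimension $k$ for a pattern with $k+1$
points. Theorem~\ref{thm:D} gives no bound on the dimension, because the number
$K$ in Lemma~\ref{lem:vdc} depends on the open sets. For a single
transformation, a bound is known \cite{YY}.

\begin{question}
In Theorem~\ref{thm:D}(1), does a single finite list of directions, depending
only on the polynomials, suffice?
\end{question}

If $T_1,\dots,T_k$ generate a non-abelian nilpotent group, the tuples
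$(g,T_1^ng,\dots,T_k^ng)$ need not form a pattern. Theorem~\ref{thm:B} then
applies only to the larger group that they generate.

\begin{question}
For minimal actions of nilpotent groups, is there a family of cubic type that
is characteristic for $\{(1,T_1^n,\dots,T_k^n)\mid n\in\Z\}$?
\end{question}

\begin{thebibliography}{99}\small

\bibitem{Alv} A.~\'Alvarez. On higher order regionally proximal relations and
topological characteristic factors for group actions. arXiv:2605.02304, 2026.

\bibitem{Austin} T.~Austin. On the norm convergence of non-conventional ergodic
averages. \emph{Ergodic Theory Dynam. Systems} 30, 2010.

\bibitem{Berg} V.~Bergelson. Weakly mixing PET. \emph{Ergodic Theory Dynam.
Systems} 7, 1987.

\bibitem{BL} V.~Bergelson and A.~Leibman. Polynomial extensions of van der
Waerden's and Szemer\'edi's theorems. \emph{J. Amer. Math. Soc.} 9, 1996.

\bibitem{BDGL} A.~Blahodatna, L.~Detmold, D.~Glasscock, and A.~N.~Le. The
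regionally proximal relation for commutative semigroup actions.
arXiv:2610.10397, 2026.

\bibitem{CDM} C.~Cabezas, S.~Donoso, and A.~Maass. Directional dynamical cubes
for minimal $\Z^d$-systems. \emph{Ergodic Theory Dynam. Systems} 40, 2020.

\bibitem{CS} F.~Cai and S.~Shao. Topological characteristic factors along cubes
of minimal systems. \emph{Discrete Contin. Dyn. Syst.} 39, 2019.

\bibitem{DS} S.~Donoso and W.~Sun. Dynamical cubes and a criteria for systems
having product extensions. \emph{J. Mod. Dyn.} 9, 2015.

\bibitem{FKu} N.~Frantzikinakis and B.~Kuca. Joint ergodicity for commuting
transformations and applications to multiple recurrence. \emph{Invent. Math.}
239, 2025.

\bibitem{FKa} H.~Furstenberg and Y.~Katznelson. Idempotents in compact
semigroups and Ramsey theory. \emph{Israel J. Math.} 68, 1989.

\bibitem{Gl94} E.~Glasner. Topological ergodic decompositions and applications
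to products of powers of a minimal transformation. \emph{J. Anal. Math.} 64,
1994.

\bibitem{Gl14} E.~Glasner. $RP^{[d]}$ is an equivalence relation: an enveloping
semigroup proof. arXiv:1402.3135, 2014.

\bibitem{GGY} E.~Glasner, Y.~Gutman, and X.~Ye. Higher order regionally
proximal equivalence relations for general minimal group actions. \emph{Adv.
Math.} 333, 2018.

\bibitem{GHSWY} E.~Glasner, W.~Huang, S.~Shao, B.~Weiss, and X.~Ye. Topological
characteristic factors and nilsystems. \emph{J. Eur. Math. Soc.} 27, 2025.

\bibitem{GMV} Y.~Gutman, F.~Manners, and P.~P.~Varj\'u. The structure theory of
nilspaces III: inverse limit representations and topological dynamics.
\emph{Adv. Math.} 365, 2020.

\bibitem{HS} N.~Hindman and D.~Strauss. \emph{Algebra in the Stone--\v Cech
Compactification}. De Gruyter, second edition, 2012.

\bibitem{Host} B.~Host. Ergodic seminorms for commuting transformations and
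applications. \emph{Studia Math.} 195, 2009.

\bibitem{HK} B.~Host and B.~Kra. Nonconventional ergodic averages and
nilmanifolds. \emph{Ann. of Math.} 161, 2005.

\bibitem{HKM} B.~Host, B.~Kra, and A.~Maass. Nilsequences and a structure
theorem for topological dynamical systems. \emph{Adv. Math.} 224, 2010.

\bibitem{HSY} W.~Huang, S.~Shao, and X.~Ye. Topological correspondence of
multiple ergodic averages of nilpotent group actions. \emph{J. Anal. Math.}
138, 2019.

\bibitem{Qiu} J.~Qiu. Polynomial orbits in totally minimal systems. \emph{Adv.
Math.} 432, 2023.

\bibitem{SX} S.~Shao and H.~Xu. Structure theorems of commuting transformations
and minimal $\mathbb R$-flows. Preprint.

\bibitem{SY} S.~Shao and X.~Ye. Regionally proximal relation of order $d$ is an
equivalence one for minimal systems and a combinatorial consequence.
\emph{Adv. Math.} 231, 2012.

\bibitem{YY} X.~Ye and J.~Yu. A refined saturation theorem for polynomials and
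applications. \emph{Proc. Amer. Math. Soc.} 153, 2025.

\end{thebibliography}

\end{document}
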